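\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\claim}[1]{\medskip\noindent{\bfseries Claim #1:}}

\title{Which curves attain the Szemer\'edi--Trotter bound?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the nondegenerate analytic two-parameter families of plane curves for which the Szemer\'edi--Trotter bound is sharp. They are exactly the families that become straight lines after a local change of coordinates. For every other family, $n$ points and $n$ curves have $o(n^{4/3})$ incidences in any compact range. This answers a question of Solymosi and Szab\'o for analytic curves of nonvanishing curvature. It also gives $o(n^{4/3})$ unit distances in the hyperbolic plane, on spheres of all but one size, and in every norm with an analytic, positively curved unit circle.
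\end{abstract}
\maketitle

\section{Introduction}

Given finitely many points and curves in the plane, we count an \emph{incidence} whenever one of the points lies on one of the curves. The basic estimate was proved for lines by Szemer\'edi and Trotter \cite{SZTR}; see \cite{SZ} for the following form.

\begin{theorem}\label{thm:szt}
If any two of $m$ simple arcs share at most one point, then these arcs have $O(n^{2/3}m^{2/3}+n+m)$ incidences with any $n$ points.
\end{theorem}

The same bound holds for unit circles \cite{SST}, for translates of a strictly convex curve, and for congruent circles on a sphere. For lines it is sharp. The lattice examples of Erd\H os and Elekes were extended by Sheffer and Silier \cite{SHSI} and by Guth and Silier \cite{GUSI}, and Currier \cite{CU} placed all of them in one construction over an arbitrary number field. Our goal is to decide for which other families of curves the bound is sharp.

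Any of these examples can be transported by a change of coordinates. The map $(x,y)\mapsto(x,y+x^2)$ takes lines to translates of a parabola, which accounts for Valtr's norm with $\Omega(n^{4/3})$ unit distances (see \cite{BMP}). Central projection takes lines to great circles, which gives $\Omega(n^{4/3})$ pairs at distance $\pi/2$ on the unit sphere \cite{EHP}. Solymosi and Szab\'o \cite{SOSZ} found all curves whose translates are images of lines. Up to affine maps there are four:
\begin{equation}\label{eq:four}
y=x^2,\qquad y=e^x,\qquad y=\log(1+e^x),\qquad y=\log\cos x.
\end{equation}
They asked whether the translates of any essentially different curve attain the bound.

Upper bounds that separate a family of curves from the lines have been much harder to find. Baire-typical norms have almost linearly many unit distances \cite{MA,ABS}, but this says nothing about a given norm. Even for the Euclidean circle, $O(n^{4/3})$ stood until a recent preprint of OpenAI \cite{OA} obtained a power saving. That proof uses heights of algebraic numbers and the factorization of $x^2+y^2$. We will instead use the order structure of the real plane, and this lets us treat all analytic families at once, algebraic or not.

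To state the result we need some terminology. A \emph{family of curves} is a connected real-analytic hypersurface $Z$ in an open subset of a product $S\times S'$ of analytic surfaces. We call the elements of $S$ points, those of $S'$ curves, and those of $Z$ \emph{flags}. The family is \emph{nondegenerate} if near each flag there are analytic coordinates $(x,y)$ on $S$ and $(a,b)$ on $S'$ in which $Z$ is given by
\[
y=Y(x,a,b),\qquad Y_b\neq0,\qquad Y_bY_{xa}-Y_aY_{xb}\ne0 .
\]
This says that locally the curves are the solutions of an analytic equation $y''=f(x,y,y')$. The family is \emph{flat} if near some flag we can take $Y=ax+b$. For $K\subset Z$, let $I_K(n,m)$ be the maximum of $|(P\times L)\cap K|$ over sets $P$ of $n$ points and $L$ of $m$ curves.

\begin{theorem}\label{thm:main}
Let $Z$ be a nondegenerate family of curves, and let $K\subset Z$ be compact with nonempty interior in $Z$.
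\begin{enumerate}
\item If $Z$ is flat, then $I_K(n,m)=\Theta_K(n^{2/3}m^{2/3}+n+m)$.
\item If $Z$ is not flat, then for every $\varepsilon>0$,
\[
I_K(n,m)\le\varepsilon\, n^{2/3}m^{2/3}+O_{K,\varepsilon}(n+m).
\]
In particular, $I_K(n,n)=o(n^{4/3})$.
\end{enumerate}
\end{theorem}

This is an analogue of the Elekes--Szab\'o theorem \cite{ELSZ}. There, an extremal count forces a group; here, it forces a projective plane. Flatness can be tested by differentiating $f$, so the theorem is easy to apply. We first answer the question of Solymosi and Szab\'o for analytic curves of nonvanishing curvature.

\begin{cor}\label{cor:trans}
Let $\Gamma$ be a compact analytic arc, or a closed analytic curve, whose curvature does not vanish. Unless $\Gamma$ lies in an affine image of one of the curves \eqref{eq:four}, any $n$ points and $n$ translates of $\Gamma$ have $o(n^{4/3})$ incidences.
\end{cor}

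\begin{cor}\label{cor:dist}
A fixed distance $r>0$ occurs $o(n^{4/3})$ times among $n$ points
\begin{enumerate}
\item in any normed plane whose unit circle is analytic with positive curvature;
\item in the hyperbolic plane;
\item on the unit sphere, provided $r\neq\pi/2$.
\end{enumerate}
\end{cor}

To our knowledge, $O(n^{4/3})$ was the best general bound in each of these settings. We also get a combinatorial characterization of constant curvature.

\begin{cor}\label{cor:geo}
Let $D$ be a small geodesic disc in an analytic Riemannian surface, and $D'$ a smaller concentric disc. The maximum number of incidences between $n$ points of $D'$ and $n$ geodesic chords of $D$ is $\Theta(n^{4/3})$ if the curvature is constant on $D$, and $o(n^{4/3})$ otherwise.
\end{cor}

The proof is by compactness and gives no rate, so for the Euclidean circle it is weaker than \cite{OA}. It does not cover degenerate flags, such as those coming from an inflection point of $\Gamma$. Analyticity cannot be replaced by smoothness. Indeed, to attain the bound it is enough for a smooth curve to agree with a parabola on a convergent sequence of abscissas containing arbitrarily long arithmetic progressions.

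Our argument draws on work on the inverse problem for lines. Passing to pieces of bounded size goes back to Solymosi \cite{SO}, and cell decompositions of extremal examples were studied by Katz and Silier \cite{KASI}. Currier, Solymosi and Yu \cite{CSY} showed that a large part of an extremal point-line arrangement has boundedly many degrees of freedom. Pach, Raz and Solymosi \cite{PRS} proposed rigidity as a way past $n^{4/3}$ for unit distances. The two new ingredients here are that an extremal configuration has a rescaled piece with an absolutely continuous limit (Section \ref{sec:rescale}), and that such a piece cannot be bent even to first order (Section \ref{sec:proof}).

\section{Preliminaries}\label{sec:prelim}

We begin with the classical test for flatness; see \cite{TR}, or \cite{OTSC} for a modern account. Write $z=y'$ and $\mathsf D=\partial_x+z\partial_y+f\partial_z$.

\begin{theorem}[Lie, Tresse]\label{thm:tresse}
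Under a change of the coordinates $(x,y)$, the two functions
\[
f_{zzzz},\qquad \mathsf D^2f_{zz}-4\mathsf Df_{yz}-f_z\mathsf Df_{zz}+4f_zf_{yz}-3f_yf_{zz}+6f_{yy}
\]
are multiplied by nonvanishing factors. An analytic equation $y''=f(x,y,y')$ is locally equivalent to $y''=0$ if and only if both vanish identically.
\end{theorem}

As $Z$ is connected and analytic, a flat family is therefore flat near every flag. In a family that is not flat, there is no flag at which both functions vanish to infinite order. We can now deduce the corollaries from Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollaries \ref{cor:trans}, \ref{cor:dist} and \ref{cor:geo}]
In the Euclidean or hyperbolic plane, divide the points into sets of bounded diameter so that each curve meets $O(1)$ of the sets. Moving each set into a fixed disc and summing the resulting bounds reduces matters to a compact set of flags. It remains to decide flatness.

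The translates of $\Gamma$ locally solve an equation $y''=f(y')$ with $f\ne0$. The two invariants are $f''''$ and $f^2f''''$. So the family is flat exactly when $x'y''-y'x''$ equals a nonzero cubic form in $(x',y')$ along $\Gamma$. Sorting real binary cubics by their roots, a linear change makes $f$ one of $1$, $z$, $z(1-z)$, $1+z^2$, and the solutions are affine images of the curves \eqref{eq:four}. A real cubic form vanishes in some direction, so a closed curve of positive curvature never gives a flat family.

Circles of radius $r$ in the hyperbolic plane, or of radius $r<\pi$ on the sphere, have geodesic curvature $\kappa=\coth r$ or $\cot r$. In isothermal coordinates their equation is $y''=(\text{cubic in }y')+\kappa\, h(x,y)(1+y'^2)^{3/2}$ with $h\neq0$. Thus $f_{zzzz}\ne0$ unless $\kappa=0$. The distance $\pi$ on the sphere is trivial. Finally, by Beltrami's theorem the geodesics of a surface form a flat family exactly when the curvature is constant.
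\end{proof}

Next we choose local coordinates. Center the coordinates at a flag, and make four substitutions, updating the notation after each. Replace $y$ by the solution $b$ of $y=Y(x,0,b)$, and then replace $b$ by $Y(0,a,b)$. Now $Y=b+ax\,h(x,a,b)$, and $h(0)\neq0$ by nondegeneracy. Replace $x$ by $xh(x,0,y)$, and then $a$ by $ah(0,a,b)$. Now $h=1$ whenever $xa=0$, so $Z$ has the equation
\begin{equation}\label{eq:model}
y=ax+b+O(x^2a^2),\qquad\text{or equivalently}\qquad b=\lambda_a(x,y)=y-ax+O(x^2a^2).
\end{equation}
The \emph{duality} $(x,y,a,b)\mapsto(a,-b,x,-y)$ preserves this form.

Fix a flag $e_0$, coordinates \eqref{eq:model} at $e_0$, and a sufficiently small $c_0>0$. We view the curves with $|a|,|b|\le c_0$ as graphs in the rectangle $R=[-c_0,c_0]\times[-2c_0,2c_0]$. The difference of two such graphs is $(a'-a)A_1(x)+(b'-b)A_2(x)$, where $A_1-x$ and $A_2-1$ are small in $C^1$, so that $A_1/A_2$ has positive derivative. This observation and its dual give:
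\begin{enumerate}
\item[(P1)] Two curves meet at most once, and if they do, the one with larger $a$ crosses the other upward. Curves with equal $a$ are disjoint.
\item[(P2)] For $q,q'\in R$, the sign of $\lambda_a(q')-\lambda_a(q)$ is a monotone function of $a$.
\end{enumerate}

\begin{definition}
A \emph{configuration} is a finite set $E$ of flags in $[-c_0,c_0]^4$. We write $P$ and $L$ for its sets of points and curves, and $s=|E|/|L|$ and $t=|E|/|P|$ for its average degrees. A sequence of configurations $E_k$ is \emph{sharp} if $s,t\to\infty$ and $|E|^3=\Omega(|P|^2|L|^2)$. It is \emph{regular} if every curve has degree $\Omega(s)$ and every point has degree $\Omega(t)$.
\end{definition}

We usually omit the index $k$, and we pass to subsequences freely. Implied constants may depend on the sequence, but not on $k$ or on the auxiliary parameters $\gamma,\delta,\sigma,\tau$. The \emph{density} of $E'\subset E$ is $|E'|/|E|$.

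The inequality defining sharpness says that $|E|=O(s^2t^2)$. Conversely, Theorem \ref{thm:szt} gives $|E|=\Omega(s^2t^2)$ once $s$ and $t$ are large. It follows that repeatedly deleting curves of degree below $s/4$ and points of degree below $t/4$ makes a sharp sequence regular, while keeping half of the flags. Also, if $E'\subset E$ uses fractions $u$ of $P$ and $v$ of $L$, then
\begin{equation}\label{eq:st}
|E'|/|E|=O\big((uv)^{2/3}+u/t+v/s\big).
\end{equation}

\begin{lemma}\label{lem:part}
Fix $\gamma,\sigma,N_1,N_2>0$. Suppose that along a sharp sequence, sets $E'\subset E$ of density at least $\gamma-o(1)$ are divided into classes of density at most $\sigma+o(1)$, so that each point meets at most $N_1$ classes and each curve at most $N_2$. Then $\gamma^4=O(\sigma N_1^2N_2^2)$.
\end{lemma}

\begin{proof}
By \eqref{eq:st} and the bound $\min(\sigma,w)\le\sigma^{1/4}w^{3/4}$, the $i$th class has density $O(\sigma^{1/4}\sqrt{u_iv_i}+u_i/t+v_i/s)$. Since $\sum u_i\le N_1$ and $\sum v_i\le N_2$, the claim follows from Cauchy--Schwarz.
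\end{proof}

We will often label the flags by elements of a fixed compact metric space, and let $\nu$ be the weak limit of the distribution of the label of a random flag. For any Borel set $A$, there are subsets $E'\subset E$ whose labels lie within $o(1)$ of $A$ and, with weights $1/|E|$, converge to $\nu|_A$. To find them, cut the space into small pieces with null boundaries, keep the right number of flags in each piece, and refine slowly. We say that these subsets \emph{realize} $A$. If the sequence is regular and the label is a pair consisting of a function of the point and a function of the curve, then \eqref{eq:st} gives
\begin{equation}\label{eq:lim}
\nu(A\times A')\le C_0\big(\nu_1(A)\,\nu_2(A')\big)^{2/3}
\end{equation}
for compact $A,A'$. Here $\nu_1,\nu_2$ are the marginals, and $C_0\geq1$ does not depend on the labels.

We need the following cutting lemma, a special case of the planar o-minimal cutting lemma of \cite{CGS}. One set \emph{crosses} another if it meets it without containing it.

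\begin{theorem}[\cite{CGS}]\label{thm:cut}
Given $N$ sets, each a half-plane or one of our curves, and $1<A<N$, we can divide $R$ into $O(A^2)$ cells, each crossed by at most $N/A$ of the sets.
\end{theorem}

\begin{lemma}\label{lem:small}
Suppose there is a sharp sequence, and let $d:\mathbb N\to(0,\infty)$ be any function. Then there is a sharp sequence with $\diam E\le d(|E|)$.
\end{lemma}

\begin{proof}
Fix a large $r$; no constant below depends on it. Take a late term $E$ of the given sequence, and put $A=s/r$. Note that $|L|=\Omega(st^2)$ and $|P|=\Omega(s^2t)$. Apply Theorem \ref{thm:cut} to $L$ together with $|L|$ equally spaced horizontal and $|L|$ equally spaced vertical half-planes. We get $O(A^2)$ cells of diameter $O(1/A)$, each crossed by $O(|L|/A)$ curves.

By \eqref{eq:st}, cells containing just one point of $P$ carry flags of total density $O(1/r)$, and we discard them. Each other occupied cell is contained in at most one curve. Split the remaining points into $O(A^2)$ groups of size at most $|P|/A^2$, each inside a cell. The flags $E'$ at the best group satisfy
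\[
|E'|=\Omega(|E|/A^2),\qquad |P'|\le|P|/A^2,\qquad |L'|=O(|L|/A).
\]
Hence $|E'|^3=\Omega(|P'|^2|L'|^2)$, $s'=\Omega(r)$ and $t'=\Omega(t)$. Theorem \ref{thm:szt} gives $|E'|=O(|E|/A^2)=O(r^2t^2)$, so in fact $s'=\Theta(r)$.

Now repeat this step on the dual side. We obtain a configuration with $O(r^4)$ flags, both average degrees $\Omega(r)$, and diameter $O(r/s+r/t)$. For each $r$ this diameter can be made as small as we like. Letting $r\to\infty$ proves the lemma.
\end{proof}

Our last preliminary concerns the linearization of the relation $y=ax+b$. For maps $\varphi,\psi:\RR^2\to\RR^2$, put
\[
T(\varphi,\psi)=\varphi_2(x,y)-a\varphi_1(x,y)-x\psi_1(a,b)-\psi_2(a,b),\qquad\text{where } y=ax+b .
\]
We give $\{y=ax+b\}$ the measure $dx\,da\,db=dx\,dy\,da$.

\begin{lemma}\label{lem:poly}
Let $\varphi,\psi$ be Borel, and suppose $T(\varphi,\psi)$ agrees with a polynomial on a set $U$ of positive measure. Then $\varphi$ and $\psi$ agree with polynomial maps on a subset of $U$ of positive measure.
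\end{lemma}

\begin{proof}
We first run the self-correction argument of Rubinfeld and Sudan \cite{RUSU}. Write $\Delta_rh(z)=h(z+r)-h(z)$. Suppose $h$ is Borel and $\{(z,r):\Delta_r^Nh(z)\neq0\}$ has Lebesgue density zero at $(z_0,0)$. We claim that as $\delta\to0$, the function $h$ agrees with some polynomial on all but $o(\delta)$ of $J=[z_0-\delta,z_0+\delta]$.

Put $c_i=(-1)^{i+1}\binom Ni$ and $H(z,r)=\sum_{i=1}^Nc_ih(z+ir)$, so that $\Delta^N_rh(z)=0$ means $h(z)=H(z,r)$. For each $z\in J$ and independent random $r,r'\in[-\delta,\delta]$, we have
\[
H(z,r)=\sum_{i,j}c_ic_jh(z+ir+jr')=H(z,r')
\]
with probability $1-o(1)$, uniformly in $z$. So $H(z,r)$ takes a single value $\tilde h(z)$ with probability $1-o(1)$. Then $\tilde h=h$ outside a set of measure $o(\delta)$, and $\tilde h$ is continuous because translation is continuous in measure. Suppose $z,z+Nw\in J$, and take random $r,r'$ of size at most $\delta/(N+1)$. With probability $1-o(1)$ we have $\tilde h(z+iw)=H(z+iw,r+ir')$ for $0\le i\le N$, and
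\[
\Delta_w^N\tilde h(z)=\sum_jc_j\,\Delta^N_{w+jr'}h(z+jr)=0 .
\]
Thus $\tilde h$ is a polynomial, as claimed.

Now discard from $U$ the points $(x,y)$ above which it has measure zero. By Fubini, there are distinct $a_1,a_2,a_3$ and a planar set $A$ of positive measure such that $(x,y,a_i)\in U$ for all $(x,y)\in A$ and all $i$. The functions $G_i=\varphi_2-a_i\varphi_1$ satisfy a linear relation with nonzero coefficients. Choose multiples $v$ of $y-a_1x$ and $w$ of $y-a_2x$ with $v+w=y-a_3x$. On $A$, up to polynomials, $G_1$ is affine in $w$ for fixed $v$, $G_2$ is affine in $v$ for fixed $w$, and $G_3=f(v+w)+vh(v+w)$ for Borel functions $f,h$.

Take $j$ differences of the linear relation in each of $v$ and $w$, with step $r$ and $j$ large. Whenever the points involved lie in $A$, we find that $v\Delta_r^{2j}h(v+w)$ equals a fixed function of $v+w$ and $r$. If this applies both at $(v,w)$ and at $(v+r,w-r)$, then $\Delta_r^{2j}h(v+w)=0$. So the claim applies near a density point of $A$, and after shrinking $A$ we may take $h$ to be a polynomial. Repeating the argument does the same for $f$, and hence for $G_3$. We treat $G_2$ likewise, and conclude that $\varphi$ is polynomial on a subset of $A$ of positive measure. Restrict $U$ to the flags above this subset, and treat $\psi$ by duality.
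\end{proof}

\section{The Normal Form}\label{sec:normal}

Under magnification every family looks like the lines. Here we choose coordinates in which the leading error cannot be removed. The normalization is that of Chern and Moser \cite{CHMO}, adapted to this setting in \cite{OTSC}. We include proofs because we need uniformity in the base flag and in two unrelated scales.

Let $\cN$ be the span of the monomials $x^ia^jb^h$ with $\min(i,j)\ge2$ and $\max(i,j)\ge4$.

\begin{lemma}\label{lem:linear}
On polynomial maps $\varphi,\psi$, the image of $T$ is a complement of $\cN$ in $\RR[x,a,b]$. The kernel of $T$ consists of the infinitesimal projective transformations.
\end{lemma}

\begin{proof}
Give $x$ and $a$ the bidegrees $(1,0)$ and $(0,1)$, and give $y$ and $b$ the bidegree $(1,1)$. With $z=ax/b$, the monomials of bidegree $(i+j,j)$ are $x^ib^jz^h$ for $\max(0,-i)\le h\le j$. The map $\psi$ accounts bijectively for those of degree at most $1$ in $x$. The others that are not in $\cN$ have
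\[
h\in\{0,1\}\ \ (i\ge2),\qquad h\in\{1,2\}\ \ (i=1),\qquad h\in\{2,3\}\ \ (i=0),\qquad h=3\ \ (i=-1).
\]
The map $\varphi$ contributes $x^ib^j(1+z)^j$ when $i\geq0$, and $x^ib^jz(1+z)^{j-1}$ when $i\ge-1$ and $j\ge1$. If two listed exponents $h,h+1$ are at most $j$, the corresponding determinant is $\binom{j-1}{h}^2-\binom{j-1}{h-1}\binom{j-1}{h+1}>0$. If only one is, it occurs with a nonzero coefficient. So $\varphi$ can produce arbitrary coefficients on the listed monomials, and the image of $T$ together with $\cN$ spans everything.

Counting dimensions, the $\varphi$ for which all listed coefficients vanish form a space of dimension $2$, $4$ and $2$ for $i=1$, $0$ and $-1$, and of dimension $0$ for other $i$. The projective vector fields have this property and form a space of dimension $8$, so they are all of these $\varphi$. Hence if $T(\varphi,\psi)\in\cN$, then $\varphi$ is projective. In that case $T(\varphi,\psi)$ has degree at most $1$ in $x$, so it is zero, and $\psi$ is the induced field on lines.
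\end{proof}

To \emph{rescale by} $(W,B)$ means to divide $x,y,a,b$ by $W,WB,B,WB$ respectively.

\begin{prop}\label{prop:normal}
Suppose $Z$ is not flat. Each flag $e$ in a neighborhood of $e_0$ has \emph{normal coordinates} of the form \eqref{eq:model}, centered at $e$ and analytic in $e$, with the following property. Let $e_k$ lie in this neighborhood, and rescale the normal coordinates at $e_k$ by positive $(W_k,B_k)\to(0,0)$. Then along a subsequence $Z$ has the equation
\begin{equation}\label{eq:pert}
y=ax+b+\varepsilon_kg_k(x,a,b),\qquad 0<\varepsilon_k=O(W_kB_k),
\end{equation}
where $g_k$ converges locally uniformly on $\RR^3$ to a nonzero polynomial $g\in\cN$.
\end{prop}

\begin{proof}
Start from \eqref{eq:model} at $e$. Give $x,a$ weight $1$ and $y,b$ weight $2$. Consider a change of coordinates by the identity plus $(\varphi,\psi)$, where $\varphi_1,\psi_1$ have weight $w-1$ and $\varphi_2,\psi_2$ have weight $w\geq3$. It adds $T(\varphi,\psi)$ to the part of $Y$ of weight $w$, and leaves lower weights alone. By Lemma \ref{lem:linear}, we can move the parts of $Y-ax-b$ into $\cN$ one weight at a time, analytically in $e$.

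At $e_0$ this process leaves a nonzero term of some weight $w_0$, since otherwise both functions in Theorem \ref{thm:tresse} would vanish to infinite order there. Its coefficient stays away from zero for $e$ near $e_0$. Run the process up to weight $2w_0+6$, and then repeat the four substitutions that gave \eqref{eq:model}. These do not affect the normalized weights, whose terms are already divisible by $x^2a^2$. This defines the normal coordinates.

After rescaling, $Y-ax-b$ becomes an analytic function
\[
G=\sum_{I=(i,j,h)}C_I\,x^ia^jb^h,\qquad C_I=c_I(e)\,W^{i+h-1}B^{j+h-1},\qquad i,j\ge2 .
\]
The ring of analytic germs in $(e,W,B)$ at $(e_0,0,0)$ is Noetherian. So the ideal generated by all the $C_I$ is generated by those of weight at most some $N\geq w_0$. Let $\varepsilon$ be the largest $|C_I|$ among these generators; then $\Omega((WB)^{w_0})\le\varepsilon\le O(WB)$. By Krull's intersection theorem, $G$ is a combination of the generators with coefficients analytic in all the variables. Cauchy's estimates then give a constant $Q$ such that $|C_I|\le Q^w\varepsilon$ for every $I$ of weight $w$, throughout a neighborhood of $(e_0,0,0)$.

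Apply this at $(e,MW,MB)$. As $C_I$ is homogeneous of degree $w-2$ in $(W,B)$, we get $|C_I|\le Q^wM^{N-w}\varepsilon$ at $(e,W,B)$. Along our sequence we may let $M\to\infty$, so the terms of weight above $N$ contribute $o(\varepsilon)$ on compact sets. Hence a subsequence of $G/\varepsilon$ converges to a nonzero polynomial. A term of $G$ outside $\cN$ has $i,j\le3$ and weight above $2w_0+6$, so $h>w_0$ and its coefficient is $o(\varepsilon)$. Thus the limit lies in $\cN$.
\end{proof}

From now on $Z$ is not flat, and $c_0$ is so small that Proposition \ref{prop:normal} covers all flags in $[-2c_0,2c_0]^4$.

\section{The Rescaling}\label{sec:rescale}

\begin{prop}\label{prop:ac}
Let $E_k$ be a sharp sequence with $d_k=\diam E_k\to0$. Along a subsequence there are a regular sharp sequence $E_k'\subset E_k$, flags $e_k$ within $O(d_k)$ of $E_k$, and positive $W_k,B_k=O(d_k)$ such that the following holds. In the normal coordinates at $e_k$, rescaled by $(W_k,B_k)$, the flags of $E_k'$ are uniformly bounded, and their limit distribution on $\{y=ax+b\}$ has bounded density.
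\end{prop}

Here is a sketch. The coordinates of a configuration could be spread over wildly different scales, so at first we ignore them and locate a point by counting the curves below it. The crossing lemma shows that in such coordinates a positive part of the points is spread like Lebesgue measure. The counting functions are monotone, and hence differentiable almost everywhere. Near a point of differentiability, three foliations by curves look like three families of parallel lines. They also look like parallel lines in the true coordinates, and this forces the two coordinate systems to be linearly related.

\begin{proof}[Proof of Proposition \ref{prop:ac}]
We may assume the sequence is regular. Order $L$ by $a$, breaking ties arbitrarily, and give the $i$th curve the \emph{rank} $\theta=(i-1)/|L|$. The letter $J$, with any decoration, will denote a half-open dyadic interval in $[0,1)$. For $q\in R$, let $F_J(q)$ be the number of curves of rank in $J$ passing strictly below $q$, divided by $|L|$. Then $F=(F_J)$ maps $R$ to the compact metrizable space $X=\prod_J[0,1]$. Let $X_0$ be the Hausdorff limit of the sets $F(R)$.

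If $F_J(q')>F_J(q)$, then $\lambda_a(q')>\lambda_a(q)$ for the parameter $a$ of some curve of rank in $J$. So (P2) has the following consequence, which passes to $X_0$.
\begin{enumerate}
\item[(M)] If $J<J'<J''$, then the increments of $F_J,F_{J'},F_{J''}$ between two points cannot have the strict signs $+,-,+$ or $-,+,-$.
\end{enumerate}

Let $\nu$ be the limit distribution of $(F(p),\theta(\ell))$ over the flags. By \eqref{eq:st}, an interval of ranks of length $\tau$ has measure $O(\tau^{2/3})$. Put $\mu_J(A)=\nu(A\times J)$ and $\mu=\mu_{[0,1)}$.

\claim{1} Under $\nu$, the conditional distribution of $\theta$ given $F$ has no atoms.

\begin{proof}
Otherwise the graph of some continuous function on a compact subset of $X$ has measure $\gamma>0$. Realize this graph. The chosen flags at any one point have ranks within $o(1)$ of each other. Divide them by intervals of rank of length $\tau$. Lemma \ref{lem:part}, with $N_1=2$ and $N_2=1$, gives $\gamma^4=O(\tau^{2/3})$, which fails for small $\tau$.
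\end{proof}

Next, take all ordered pairs of distinct curves $\ell,\ell'\in L$ that meet at a point $q$ lying on at most $1+|L|/\sqrt s$ curves. Put mass $|L|^{-2}$ at $(F(q),\theta(\ell),\theta(\ell'))$, and let $\chi$ be the limit measure. Its marginal on the two ranks is at most Lebesgue measure. Write $\chi_{J,J'}(A)=\chi(A\times J\times J')$.

\claim{2} If $J<J'$, the image of $\chi_{J,J'}$ under $(F_J,F_{J'})$ is at most Lebesgue measure. Also, a set that is null for every $\chi_{J_1,J_2}$ with $J_1<J_2$ inside $J$ is null for $\mu_J$.

\begin{proof}
The $i$th \emph{level} of a set of graphs is the graph of their $i$th smallest value. By (P1), a level of the curves of rank in $J'$ can only cross a level of those of rank in $J$ upward, so the two meet at most once. The curves of either class through $q$ occupy consecutive levels there. We can therefore assign to the counted pairs distinct pairs of level indices, each within $o(|L|)$ of $|L|(F_J(q),F_{J'}(q))$. This proves the first statement.

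For the second, we use the crossing lemma as in \cite{SZ}: a simple graph with $v$ vertices and $e\ge4v$ edges has crossing number at least $e^3/(64v^2)$. Let $A$ be compact with $\mu_J(A)=\gamma>0$, and realize $A\times J$. On each curve, join consecutive chosen points by arcs. By (P1), each curve has at most $2\sqrt s$ arcs that are met by more than $|L|/\sqrt s$ other curves; delete these. We are left with a simple graph on $P$ with $(\gamma-o(1))|E|$ edges, along each of which $F$ varies by $o(1)$. So $\Omega(\gamma^3|E|^3/|P|^2)=\Omega(\gamma^3|L|^2)$ pairs of curves meet on the remaining arcs, and all these pairs are counted by $\chi$. Hence $\chi_{J,J}(A)>0$. Since the diagonal $\theta=\theta'$ is null, some $\chi_{J_1,J_2}(A)$ is positive.
\end{proof}

\claim{3} There are maps $\zeta=(\zeta_1,\zeta_2):P\to\RR^2$ and parameters $a_1<a_2<a_3$ of curves in $L$ such that the following hold, with $(\Lambda_1,\Lambda_2,\Lambda_3)=(\zeta_1,\zeta_1+\zeta_2,\zeta_2)$.
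\begin{enumerate}[(i)]
\item Each point of $\RR^2$ is within $o(1)$ of $\zeta(P)$.
\item For fixed $\tau>0$ and large $k$, if $|\zeta(p)|,|\zeta(p')|\le1/\tau$ and $\Lambda_i(p')\geq\Lambda_i(p)+\tau$, then $\lambda_{a_i}(p')>\lambda_{a_i}(p)$.
\item For each of $i=1,2$ there is a sharp sequence $E'\subset E$ on which $a_i\le a\le a_{i+1}$, and on which $\zeta$ is bounded and has a limit distribution of bounded density.
\end{enumerate}

\begin{proof}
By Claim 1 there are $J_0<J_*$ such that $\mu_{J_0}$ and $\mu_{J_*}$ are not mutually singular. By Claim 2, $\mu_{J_*}$ is not singular to $\chi_{J_-,J_+}$ for some $J_-<J_+$ inside $J_0$. Define $\pi(\xi)=(-\xi_{J_-},\xi_{J_+})$ for $\xi\in X$. By Claim 2 again, $\pi_*\mu_{J_*}$ has a nonzero absolutely continuous part.

Let $J\subset J_*$. By (M), if $\xi,\xi'\in X_0$ and $\pi\xi<\pi\xi'$ in both coordinates, then $\xi_J\le\xi'_J$. Put $f_J(z)=\sup\{\xi_J:\xi\in X_0,\ \pi\xi<z\}$, with $\sup\emptyset=0$. This function is nondecreasing in each variable, so it is differentiable almost everywhere \cite{CHCR}. Moreover $f_J(\pi\xi)\le\xi_J\le f_J(z')$ whenever $z'>\pi\xi$. At a point $z$ of differentiability, with gradient $D_J$, we get
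\begin{equation}\label{eq:diff}
\xi_J=f_J(z)+D_J\cdot(\pi\xi-z)+o(|\pi\xi-z|)\qquad(\xi\in X_0).
\end{equation}

Let $\rho_z$ be the conditional distribution of $\theta$ given $\pi F=z$, multiplied by the density of $\pi_*\mu$ at $z$. Write $Q_\delta=z+[-\delta,\delta]^2$. Lebesgue-almost every $z$ has the following properties.
\begin{enumerate}[(a)]
\item Equation \eqref{eq:diff} holds for all $J\subset J_*$, the measure $\rho_z$ has no atoms, and $z$ is a Lebesgue point of every $\pi_*\mu_J$, with density $\rho_z(J)$.
\item If $J\subset J_*$ and $\rho_z(J)>0$, then $D_{J_1},D_{J_2}$ are linearly independent for some $J_1<J_2$ inside $J$.
\item If $v_k(\delta)$ is the fraction of $L$ that has rank in $J_*$ and contains a point $q$ with $\pi F(q)\in Q_\delta$, then $\liminf_{\delta\to0}\liminf_k v_k(\delta)/\delta<\infty$.
\end{enumerate}
Here (a) uses Claim 1. For (b), Claim 2 shows that almost everywhere on $\{\rho_z(J)>0\}$, some $\pi_*\chi_{J_1,J_2}$ has positive density. By Claim 2 and \eqref{eq:diff}, this density is at most $|\det(D_{J_1},D_{J_2})|$. For (c), both coordinates of $\pi F$ are monotone along a curve of rank in $J_*$, by (P1). So each curve is counted for a set of $z$ of area $O(\delta)$, and Fatou's lemma applies. Fix such a $z$ with $\rho_z(J_*)>0$.

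If $D_J\neq0$, write its direction as $(\sin\omega_J,\cos\omega_J)$ with $0\le\omega_J\le\pi/2$. Then $J_1<J_2$ implies $\omega_{J_1}\le\omega_{J_2}$. Indeed, suppose $\omega_{J_2}<\omega<\omega_{J_1}$. By (a), $\pi(X_0)$ has points within $o(\delta)$ of $z$ and of $z+\delta(-\cos\omega,\sin\omega)$. Between them, the coordinates indexed by $J_+,J_1,J_2$ have increments of signs $+,-,+$, contrary to (M).

Call $\alpha$ in the interior of $J_*$ \emph{two-sided} if $\rho_z$ charges every interval with endpoint $\alpha$. There are uncountably many such $\alpha$. To each, attach the interval $[\sup_{J<\alpha}\omega_J,\ \inf_{J>\alpha}\omega_J]$. By (b) these intervals are pairwise disjoint, so all but countably many are single angles. Choose two-sided $\alpha_1<\alpha_2<\alpha_3$ with single angles $\omega_1<\omega_2<\omega_3$, and let $a_i$ be the parameter of the curve of rank nearest $\alpha_i$.

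By (c), we can pass to a subsequence and let $\delta=\delta_k\to0$ as slowly as we wish, with $v_k(\delta)=O(\delta)$. Put $\zeta(p)=(\pi F(p)-z)/\delta$. Then (a) gives (i), and \eqref{eq:diff} gives
\[
F_J(p)=f_J(z)+\delta\big(D_J\cdot\zeta(p)+o(1)\big)
\]
for fixed $J\subset J_*$ and bounded $\zeta(p)$. Suppose $(\sin\omega_i,\cos\omega_i)\cdot\zeta$ increases by at least $\tau$ from $p$ to $p'$. Take $J<\alpha_i<J'$ with $\omega_J,\omega_{J'}$ close to $\omega_i$. Both $F_J$ and $F_{J'}$ then increase, so $\lambda_{a_i}$ increases by (P2). The middle of our three directions is a positive combination of the other two, so a fixed linear change of $\zeta$ gives (ii). By (i) and (ii) the $a_i$ are distinct.

For (iii), take $J$ strictly between $\alpha_i$ and $\alpha_{i+1}$ with $\rho_z(J)>0$. Let $E'$ consist of the flags with $\pi F(p)\in Q_\delta$ and $\theta(\ell)\in J$. By (a), regularity and (c),
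\[
|E'|=\Omega(\delta^2|E|),\qquad |P'|=O(\delta^2|P|),\qquad |L'|=O(\delta|L|).
\]
As $\delta\to0$ slowly, $E'$ is sharp. By (a), the limit distribution of $\zeta$ on $E'$ is uniform on a parallelogram.
\end{proof}

We now return to the true coordinates. Put $\beta=a_2-a_1$, $\beta'=a_3-a_2$, $c=\beta'/(\beta+\beta')$ and $B=c\beta=(1-c)\beta'$. Then $B\le\min(\beta,\beta')\le2B$, and we may assume $c$ converges. The functions $\tilde y=\lambda_{a_2}$ and $\tilde x=-\partial_a\lambda_a|_{a=a_2}$ are uniformly bi-Lipschitz coordinates on $R$. Let $u=c\lambda_{a_1}$ and $v=(1-c)\lambda_{a_3}$. Taylor expansion in $a$ shows that increments between any two points satisfy
\begin{equation}\label{eq:web}
(\Delta u,\Delta v)=\big(c\Delta\tilde y+B\Delta\tilde x,\ (1-c)\Delta\tilde y-B\Delta\tilde x\big)+o\big(|B\Delta\tilde x|+|\Delta\tilde y|\big).
\end{equation}
The linear map of $(B\Delta\tilde x,\Delta\tilde y)$ on the right has bounded entries and determinant $1$. In particular $\Delta\tilde y=\Delta u+\Delta v+o(|\Delta u|+|\Delta v|)$. Fix $p_0\in P$ with $\zeta(p_0)\to0$.

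\claim{4} There are $H=H_k>0$ such that $(u,v)(p)-(u,v)(p_0)=H(\zeta(p)+o(1))$, uniformly for bounded $\zeta(p)$.

\begin{proof}
For real $h$, let $u[h]$ be the value of $u$ at a point with $\zeta\to(h,0)$, and let $v[h]$ be the value of $v$ at a point with $\zeta\to(0,h)$. For a fixed interval $I=[h,h']$, put $u(I)=u[h']-u[h]$, and define $v(I)$ likewise. Both are positive for large $k$, by (ii).

Suppose $|I|>|I'|$. By (i) we can choose two points between which $\zeta_1$ increases across an interval slightly inside $I$, while $\zeta_2$ decreases across an interval slightly containing $I'$. By (ii), we have $0<\Delta u<u(I)$, $-\Delta v>v(I')$ and $\Delta\tilde y>0$. Hence $u(I)\ge(1-o(1))v(I')$. The same holds with $u$ and $v$ exchanged. Passing through an intermediate length, we also get $u(I)\ge(1-o(1))u(I')$.

Apply these comparisons to subdivisions of $I$ and $[0,1]$ into equal parts. With $H=u([0,1])$, they give $u(I)/H\to|I|$ and $v(I)/H\to|I|$ for every $I$. The claim follows, since (ii) traps $u(p)$ and $v(p)$ between values taken on a fine fixed grid.
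\end{proof}

Put $W=H/B$. By Claim 4 and \eqref{eq:web}, the increment of $(\tilde x/W,\tilde y/H)$ from $p_0$ to $p$ is a fixed invertible linear function of $\zeta(p)$, up to $o(1)$. By (i), this implies $W=O(d_k)$; also $B=O(d_k)$. Take $E'$ from (iii), using the shorter of $[a_1,a_2]$ and $[a_2,a_3]$, and make it regular. Let $e_k$ consist of $p_0$ and the curve through it with parameter $a_2$.

Pass to the normal coordinates at $e_k$. Both $y$ and $\tilde y-\tilde y(p_0)$ vanish on the base curve. So on $E'$ we have $y=(c'+o(1))\Delta\tilde y$ and $x=(c''+o(1))\Delta\tilde x+O(H)$, with nonzero constants $c',c''$ and $H=o(W)$. The curves of $E'$ are within $O(B)$ of the base curve, so $a=O(B)$, and then $b=O(WB)$ by \eqref{eq:model}. After rescaling by $(W,B)$, the flags of $E'$ are therefore bounded. Their limit distribution $\nu'$ lives on $\{y=ax+b\}$, and its point marginal $\nu'_1$ has bounded density.

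\claim{5} The measure $\nu'$ has bounded density.

\begin{proof}
If $(a,b)$ lies in a square $A$ of side $\delta$, then $(x,y)$ lies in a strip of width $O(\delta)$. So \eqref{eq:lim} gives $\nu'_2(A)=O((\delta\nu'_2(A))^{2/3})$, that is, $\nu'_2(A)=O(\delta^2)$. Thus $\nu_2'$ has bounded density.

Now cut the ranges of $x$ and $a$ into intervals of length $\delta$. For $a$ in the interval starting at $a_0$, also cut the range of $y-a_0x$ into intervals of length $\delta^2$. We call the resulting sets \emph{$\delta$-boxes}. Each has volume $\delta^4$, and its projections to the $(x,y)$ and $(a,b)$ planes have area $O(\delta^3)$. By \eqref{eq:lim}, its measure is $O(\delta^4)$.
\end{proof}

\noindent This proves Proposition \ref{prop:ac}.
\end{proof}

\section{The Proof}\label{sec:proof}

We again start with a sketch. A sharp configuration of extremely small diameter is, after rescaling, very close to an exact arrangement of points and lines. We choose a nearly closest arrangement and divide the displacements by their typical size. In the limit we get a solution of $T(\varphi,\psi)=\kappa g$ on a set of positive measure. The solution must be polynomial, so $\kappa=0$ and the displacement is projective. But then a projective transformation would have given a much closer arrangement.

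\begin{proof}[Proof of Theorem \ref{thm:main}]
Cover $K$ by finitely many neighborhoods as in Section \ref{sec:prelim}. The upper bound in (1) follows from (P1) and Theorem \ref{thm:szt}. For the lower bound, take flat coordinates inside $K$ and shrink an extremal point-line arrangement into them by an affine map.

Suppose (2) fails. Then one of the neighborhoods contains a sharp sequence. By compactness, for each $N$ there is $0<d(N)\le1/N$ with the following property. Take a bipartite graph with at most $N$ edges and no isolated vertices, whose vertices carry coordinates $(x,y)$ or $(a,b)$ in $[-N,N]^2$, with $|y-ax-b|\le d(N)$ on each edge. Then the vertices can be moved by at most $1/N$ so that $y=ax+b$ on each edge. Distinct vertices are allowed to coincide.

Apply Lemma \ref{lem:small} with this function, and then Propositions \ref{prop:ac} and \ref{prop:normal}. We obtain a regular sharp sequence, which we call $E$, and we work in its rescaled coordinates. Its flags are bounded, satisfy \eqref{eq:pert}, and have a limit distribution of bounded density. So for fixed $\delta$ and large $k$, each $\delta$-box holds flags of density $O(\delta^4)$. Each point meets at most one box for each interval of $a$, and each curve meets at most three for each interval of $x$.

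A \emph{model} of $E$ assigns a point of the real projective plane to each $p\in P$ and a line to each $\ell\in L$, so that the flags of $E$ become incidences. It need not be injective. The \emph{displacement} of a flag is the distance in $\RR^4$ between its coordinates and those in the model, taken to be infinite if the latter do not exist. With $C_0$ from \eqref{eq:lim}, put $\gamma_0=C_0^{-3}$. The \emph{error} of a model is the least number that bounds the displacement on a set of flags of density at least $\gamma_0/2$. Define
\begin{equation}\label{eq:eta}
\eta_k=\varepsilon_k+\inf\{\text{errors of models of }E_k\}.
\end{equation}
If $N$ is the size of the configuration supplied by Lemma \ref{lem:small}, then $\varepsilon_k=O(d(N)^2)$. So $\eta_k\to0$ by the choice of $d$.

Choose models of error at most $\eta_k$. Let $\dot p=(\dot x,\dot y)$ and $\dot\ell=(\dot a,\dot b)$ be the actual coordinates minus the model coordinates, divided by $\eta_k$. They take values in $\RR^2\cup\{\infty\}$. Let $\nu$ be the limit distribution of $(p,\dot p,\ell,\dot\ell)$, and let $\nu^0$ be its restriction to $|\dot p|,|\dot\ell|\le1$. Then $\nu^0$ has mass at least $\gamma_0/2$. We may assume $\varepsilon_k/\eta_k\to\kappa\in[0,1]$. Subtracting the incidence relation of the model from \eqref{eq:pert}, we find that wherever $\dot p$ and $\dot\ell$ are bounded,
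\begin{equation}\label{eq:lin}
u:=\dot y-a\dot x=x\dot a+\dot b+\kappa g(x,a,b)+o(1).
\end{equation}
Different points with the same limit might have different values of $\dot p$. The first three claims deal with this.

\claim{1} A Borel set of triples $(p,\dot p,a)$ is $\nu^0$-null if its section over each $(p,\dot p)$ has Lebesgue measure zero. The same holds for triples $(\ell,\dot\ell,x)$.

\begin{proof}
We may assume the set is compact; let $\gamma$ be its measure. Given $\sigma>0$, compactness shows that for small $\delta$, all sections of its $2\delta$-neighborhood have length below $\sigma$. Realize the set and divide the chosen flags into $\delta$-boxes. Each point meets at most $\sigma/\delta$ classes, and each curve meets $O(1/\delta)$. Lemma \ref{lem:part} gives $\gamma^4=O(\sigma^2)$, so $\gamma=0$. The second statement is dual.
\end{proof}

\claim{2} Under $\nu^0$, the conditional distribution of $u$ given $(p,\ell)$ is purely atomic.

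\begin{proof}
Suppose the nonatomic part has mass $\gamma>0$, and restrict to it. Cut $\RR$ into intervals $I$ of length $\tau$, and let $f_I$ be the density of the $(p,\ell)$-marginal of the portion with $u\in I$. Then $\max_If_I\to0$ almost everywhere as $\tau\to0$. Given $\sigma>0$, fix $\tau$ so that we keep mass $\gamma/2$ on restricting further to $\max_If_I\le\sigma$. Realize what is left.

Classify the chosen flags by their $\delta$-box and the interval $I$ containing $u$, where $\delta$ is much smaller than $\tau$. Each class has density at most $\sigma\delta^4+o(1)$. By \eqref{eq:lin}, $u$ varies by $O(\delta)+o(1)$ among flags in one box that share a point, or that share a curve. So each point and each curve meets $O(1/\delta)$ classes. Lemma \ref{lem:part} gives $\gamma^4=O(\sigma)$, which fails for small $\sigma$.
\end{proof}

\claim{3} There are Borel maps $\varphi,\psi$ with $\nu^0\big(\dot p=\varphi(p),\ \dot\ell=\psi(\ell)\big)>0$.

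\begin{proof}
We use the Lusin--Novikov theorem: a Borel set with countable sections is a countable union of Borel graphs. By Claim 2, $\nu^0$ is carried by countably many graphs $u=u_i(p,a)$. By Claim 1, for almost every $(p,\dot p)$ there is an $i$ such that $\dot y-a\dot x=u_i(p,a)$ on a set of $a$ of positive length. For fixed $p$ and $i$, the sets belonging to different $\dot p$ share at most one element, so only countably many have positive length. Thus the distribution of $(p,\dot p)$ is carried by countably many Borel graphs. By \eqref{eq:lin}, the same argument applies to $x\dot a+\dot b$ and $(\ell,\dot\ell)$. Some pair of these graphs has positive measure.
\end{proof}

The flags $(p,\ell)$ on the event in Claim 3 have an absolutely continuous distribution. On the set where its density is positive, \eqref{eq:lin} gives $T(\varphi,\psi)=\kappa g$ almost everywhere. By Lemma \ref{lem:poly}, we may assume in Claim 3 that $\varphi$ and $\psi$ are polynomial, and then $T(\varphi,\psi)=\kappa g$ identically. Since $g$ is a nonzero element of $\cN$, Lemma \ref{lem:linear} shows that $\kappa=0$ and that $(\varphi,\psi)$ is an infinitesimal projective transformation.

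Apply to the $k$th model the flow of this transformation for time $\eta_k$. This gives new models. Redefine $\dot p$, $\dot\ell$ and $\nu$ using them, with the same $\eta_k$. We now have
\[
\varepsilon_k=o(\eta_k),\qquad \gamma_1:=\nu(\dot p=\dot\ell=0)>0 .
\]

\claim{4} We have $\gamma_1\ge\gamma_0$.

\begin{proof}
Fix $\tau>0$, let $\gamma=\nu(\dot\ell=0,\ |\dot p|\ge\tau)$, and realize this event. Suppose two of the chosen flags share a point $p$, and their values of $a$ differ by at least a fixed $\delta$. The two model lines are transversal, and they pass within $o(\eta_k)$ of $p$ because $\varepsilon_k=o(\eta_k)$. They meet at the model of $p$, so $\dot p=o(1)$, which is impossible for large $k$.

So if we divide the chosen flags by intervals of $a$ of length $\delta$, each point meets at most two classes and each curve meets one. The classes have density $O(\delta)$, and Lemma \ref{lem:part} gives $\gamma^4=O(\delta)$. Hence $\gamma=0$. Together with the dual argument, this shows that $\nu(\dot p=0)=\nu(\dot\ell=0)=\gamma_1$. Now \eqref{eq:lim} gives $\gamma_1\le C_0\gamma_1^{4/3}$, as required.
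\end{proof}

By Claim 4, the new models have error $o(\eta_k)$. Since also $\varepsilon_k=o(\eta_k)$, this contradicts \eqref{eq:eta}, and Theorem \ref{thm:main} follows.
\end{proof}

\end{document}
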